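\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem*{quest}{Question}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
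\newcommand{\oA}{\overline A}
\newcommand{\om}{\overline m}
\newcommand{\wt}{\widetilde}
\newcommand{\lot}{\otimes^{\mathbf L}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Ai}{$\mathrm A_\infty$}
\newcommand{\Po}[2]{\operatorname{P}^{#1}_{#2}(t)}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\soc}{soc}

\begin{document}
\title{Golod rings and Poincar\'e series in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quotient of a regular local ring by an unmixed ideal of height two is a complete intersection or a Golod ring. There is no hypothesis on the depth or the characteristic; the Cohen--Macaulay case is a 1964 theorem of Scheja. The result applies to every projective variety of codimension two. The proof pulls an \Ai-structure on the minimal resolution back to the blowup of the ideal, where a vanishing theorem forces it to be minimal. In higher codimension the method bounds the length of non-zero products in Koszul homology. In the opposite direction, we show that the Hilbert series of every finitely presented algebra generated in degree one is encoded in the Poincar\'e series of a ring in four variables. That ring can be taken Artinian, or of codimension two with one embedded prime.
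\end{abstract}

\maketitle

\section{Introduction}

Let $(Q,\fn,k)$ be a regular local ring of dimension $n$, and let $R=Q/I$ with $0\ne I\subseteq\fn^2$. Serre bounded the Poincar\'e series of $k$ over $R$, coefficient by coefficient, in terms of the finite resolution of $R$ over $Q$:
\begin{equation}\label{serre}
\Po Rk=\sum_{i\ge0}\dim_k\Tor^R_i(k,k)\,t^i\ \preccurlyeq\ \frac{(1+t)^n}{1-t\bigl(\Po QR-1\bigr)}.
\end{equation}
The ring $R$ is Golod when equality holds. Burke \cite{Bu} showed that this happens exactly when the minimal $Q$-free resolution of $R$ has a minimal \Ai-structure. He deduced that the minimal resolution of every finitely generated module over such a ring can be built from finite data. Golod rings and complete intersections are the two basic classes of rings whose infinite resolutions are understood, and one would like to know which of the rings met in geometry belong to them.

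Several operations on ideals produce Golod rings. Examples are powers of homogeneous ideals in characteristic zero \cite{HH} and products of ideals in dimension three \cite{LV}. There are also two classical numerical criteria. Shamash \cite{Sha} proved that $R$ is Golod if $I$ has height one. Scheja \cite{Sc} proved that $R$ is a complete intersection or Golod if $\pd_QR\le2$. For ideals of height two, Scheja's hypothesis says that $R$ is Cohen--Macaulay, so that the Hilbert--Burch theorem describes its resolution. A prime ideal of height two, however, can have an arbitrarily long resolution, and explicit descriptions exist only for special families, such as lattice ideals \cite{PS}. Our main result is that the length of the resolution plays no role.

\begin{introthm}\label{thmA}
If every associated prime of $I$ has height two, then $R$ is a complete intersection or a Golod ring.
\end{introthm}

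The theorem holds in all characteristics, including mixed characteristic. In particular, it covers every complete local domain whose embedding dimension exceeds its dimension by two. Localizing at the vertex of a cone gives the following.

\begin{introcor}
Let $X\subset\mathbb P^m_k$ be a closed subscheme of pure codimension two with no embedded components. Then $X$ is a complete intersection, or its homogeneous coordinate ring is Golod.
\end{introcor}

To our knowledge this is new even for smooth curves in $\mathbb P^3$. Theorem \ref{thmA} also makes the theory of modules over Golod rings available. For example, \cite[6.16]{Bu}, \cite[\S5.3]{Av98} and \cite{Jo} give, in this order, the three statements below.

\begin{introcor}
Let $R$ be as in Theorem \ref{thmA} and not a complete intersection, and let $M,N$ be finitely generated $R$-modules.
\begin{enumerate}
\item The minimal $R$-free resolution of $M$ can be constructed in finitely many steps.
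\item The series $\Po RM$ is rational, with the denominator in \eqref{serre}.
\item If $\Tor^R_i(M,N)=0$ for $i\gg0$, then $M$ or $N$ has finite projective dimension.
\end{enumerate}
\end{introcor}

The method gives information in every codimension. Let $\oA=\Tor^Q(R,k)$ be the Koszul homology algebra of $R$, and let $\oA_+$ be its ideal of elements of positive degree. A product of more than $\pd_QR$ elements of $\oA_+$ is zero for degree reasons. We replace the projective dimension by a number that is often much smaller.

\begin{introthm}\label{thmB}
Let $c$ be the largest height of an associated prime of $I$. Then $(\oA_+)^{c+1}=0$. If $R$ is reduced and equidimensional, then $(\oA_+)^c\neq0$ if and only if $R$ is a complete intersection.
\end{introthm}

The closest earlier result is due to Bruns \cite{Br}. He proved, for rings containing a field, that a product of more than $\hgt I$ classes \emph{of degree one} is zero.

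Our last theorem shows what can happen once the codimension is raised, or an embedded prime is allowed. The series $\Po Rk$ is rational when $\pd_QR\le3$ \cite{AKM}, and so whenever $n\le3$. Anick's counterexample to the rationality question of Serre and Kaplansky has $n=5$ \cite{An}. We show that four variables already produce every kind of behavior.

\begin{introthm}\label{thmC}
Let $k$ be a field, let $\Gamma$ be a finitely presented connected graded associative $k$-algebra generated in degree one, and let $h\in\{2,3,4\}$. There are a homogeneous ideal $I\subset k[x_1,\dots,x_4]$ of height $h$, with quotient $R$, and Laurent polynomials $p,q$ with $q\neq0$, such that
\[\frac{(1+t)^4}{\Po Rk}=p(t)+q(t)\Hilb_\Gamma(t^3).\]
Moreover, $I$ has finite colength in an ideal generated by $h$ of the variables. In particular, $\Po Rk$ can be transcendental for each such $h$, over every field.
\end{introthm}

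By \cite{AG}, the Poincar\'e series of any Noetherian local $k$-algebra with residue field $k$ is rationally related to such a Hilbert series. The case $h=4$ concerns Artinian rings of embedding dimension four. Roos studied this embedding dimension extensively by computer \cite{Roos16}, and we claim no priority for an individual irrational example; the point of the theorem is that every $\Gamma$ occurs. The case $h=2$ shows that one embedded prime can destroy rationality in Theorem \ref{thmA}.

Let us outline the proof of Theorem \ref{thmA}. It is not enough to show that the product on $\oA_+$ is trivial \cite{Kat}, so we work with all the operations $m_p$ of an \Ai-structure. Each closed point $y$ of the blowup $Y$ of $I$ determines a hyperplane $\cI(y)$ of $\oA_+$, and these hyperplanes are the fibers of a complex of vector bundles $\cI$. When their first and last arguments lie in $\cI$, the $m_p$ assemble into one morphism of complexes on $Y$. For degree reasons, this morphism is zero in the derived category over each prime of height two. A vanishing theorem carries that information from the associated primes of $I$ to the closed point. It follows that the first non-zero operation on $\oA_+$ vanishes whenever its outer arguments lie in a common $\cI(y)$. After a deformation there are three independent such hyperplanes, and so the operation is zero.

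Vanishing theorems on blowups have a long history in local algebra. Roberts used them in place of Cohen--Macaulay modules \cite{Rob}. Ein, Lazarsfeld and Smith used them to obtain bounds governed by the heights of associated primes \cite{ELS}, and Lazarsfeld and Lee to restrict syzygies \cite{LL}. Pulling a free complex back to a blowup is also central to the approach to the Brian\c con--Skoda theorem in \cite{MMRS}. What is new here is the application to multiplicative structure. The proof of Theorem \ref{thmC} is independent of this and elementary. It combines ideals of the form $gJ$, as in \cite{Sha}, with bimodules over free algebras, whose relevance to Poincar\'e series goes back to Roos \cite{Roos05}.

\section{Conventions}\label{conv}

Until Section \ref{four}, $(Q,\fn,k)$ is a regular local ring of dimension $n$, the ideal $I$ is non-zero and proper, and $R=Q/I$ has maximal ideal $\fm$. We assume $I\subseteq\fn^2$ only where we say so. The largest height of an associated prime of $I$ is denoted $c$.

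Complexes are indexed homologically, with $M[1]_i=M_{i-1}$ and $H^i=H_{-i}$. We let $A\to R$ be the minimal $Q$-free resolution, with $A_0=Q$, and set $A_+=A_{\ge1}$. The algebra $\oA=A\otimes_Qk=\Tor^Q(R,k)$ is graded commutative, and its elements of odd degree square to zero. For a vector bundle $\mathcal F$, or a complex of them, $\mathcal F^\vee$ is the dual and $\mathcal F(y)=\mathcal F\otimes k(y)$ is the fiber at a point $y$.

The analytic spread $\ell(I)$ is the dimension of the ring $\bigoplus_jI^j/\fn I^j$. One has $\ell(I)\ge\hgt I$. By a theorem of Cowsik and Nori \cite{CN}, a radical ideal with $\ell(I)=\hgt I$ is generated by a regular sequence.

There is a flat local map $Q\to Q'$ such that $Q'$ is a complete regular local ring with maximal ideal $\fn Q'$ and algebraically closed residue field. Passing to $Q'$ extends the scalars of $\oA$ and does not change $\ell(I)$. It does not change $c$ either. Indeed, the associated primes $\fp$ of $I$ are the contractions of the associated primes $\fp'$ of $IQ'$, and $\hgt\fp=\pd_{Q_\fp}R_\fp=\hgt\fp'$ by the Auslander--Buchsbaum formula and flatness.

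\section{Vanishing on the blowup}\label{blowup}

In this section $Q$ is complete and $k$ is algebraically closed. We prove the vanishing result on which Theorems \ref{thmA} and \ref{thmB} rest.

Let $Y$ be the blowup of $I$. It is an integral scheme, projective and birational over $\Spec Q$. The ideal sheaf $\cL=I\cO_Y$ is invertible, and there is an exact sequence of vector bundles
\begin{equation}\label{taut}
0\to\cK\to A_1\otimes_Q\cO_Y\to\cL\to0.
\end{equation}

\begin{defn}
Set $\cA=A\otimes_Q\cO_Y$. Let $\cI\subset\cA$ be given by
\[\cI_0=0,\qquad\cI_1=\cK,\qquad\cI_i=\cA_i\quad\text{for }i\ge2.\]
\end{defn}

Since $\cL\subseteq\cO_Y$, the bundle $\cK$ is the kernel of $\cA_1\to\cA_0$, and so $\cI$ is a subcomplex. A closed point $y\in Y$ lies over $\fn$ and has residue field $k$. It gives a non-zero functional $\epsilon_y:\oA_1\to\cL(y)\cong k$. As \eqref{taut} is locally split, $\cI(y)$ is the subcomplex
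\[\cI(y)=\ker\epsilon_y\oplus\oA_{\ge2}\]
of $\cA(y)=\oA$. In particular, its differential is zero.

\begin{lem}\label{hyper}
Let $s<\ell(I)$. A $k$-multilinear map on $(\oA_+)^{\times s}$ that vanishes on $\cI(y)^{\times s}$ for every closed point $y\in Y$ is zero.
\end{lem}

\begin{proof}
The closed fiber of $Y$ has dimension $\ell(I)-1\ge s$, and $y\mapsto\epsilon_y$ embeds it in the projective space of one-dimensional quotients of $\oA_1$. So there are closed points $y_0,\dots,y_s$ whose functionals are linearly independent. Choose a basis of $\oA_1$ in which these functionals are coordinates, and extend it by a basis of $\oA_{\ge2}$. Each basis vector lies outside at most one of the $\cI(y_i)$. Hence any $s$ basis vectors lie in a common $\cI(y_i)$.
\end{proof}

The following known theorem is the only deep result we use.

\begin{thm}\label{kodaira}
There is a surjective morphism of schemes $X\to Y$ such that
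\[H^i\bigl(\RG_\fn\RG(X,\cL_X^{-a})\bigr)=0\qquad\text{for all } i<n \text{ and } a\ge0,\]
where $\cL_X$ is the pullback of $\cL$.
\end{thm}

\begin{proof}[References]
For $a\ge0$ the bundle $\cL^a$ is globally generated. It is big relative to $\Spec Q$, because $Y\to\Spec Q$ is birational.

If $k$ has positive characteristic, take for $X$ the absolute integral closure $Y^+$. By \cite[Corollary 3.7]{BMP}, which rests on \cite{Bh}, one has $H^i(\RG_\fn\RG(Y^+,L^{-1}))=0$ for $i<\dim Y$ and every big semiample line bundle $L$ on $Y$.

If $k$ has characteristic zero, take for $X$ a resolution of singularities of $Y$, which exists by Hironaka's theorem. By \cite[Theorem A]{Mu}, one has $H^i(X,\omega_X\otimes L)=0$ for $i>0$ and every relatively big and semiample line bundle $L$ on $X$. By Grothendieck duality and local duality, this is the stated vanishing.
\end{proof}

\begin{thm}\label{key}
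Let $\cM$ be a bounded complex of vector bundles on $Y$ such that
\begin{enumerate}
\item $\cM_i=0$ for $i<c$, and
\item each $\cM_i$ is a finite direct sum of bundles $\cK^{\otimes j}$ with $0\le j\le c$.
\end{enumerate}
Then for every morphism of complexes $\theta:\cM\to\cA$ and every closed point $y\in Y$, the induced map $H_*(\cM(y))\to\oA$ is zero.
\end{thm}

\begin{proof}
For a scheme $Z$ over $Y$ and a finitely generated $Q$-module $N$, set
\[T_Z(N)=\Hom_{D(Z)}(\cM_Z,\cO_Z\lot_QN)=H^0\bigl(\RG(Z,\cM_Z^\vee)\lot_QN\bigr).\]
The second equality holds because $N$ has a finite free resolution. This is a $Q$-linear functor of $N$, compatible with pullback in $Z$. The morphism $\theta$ defines an element of $T_Y(R)$.

\emph{Step 1: $T_Y(R)$ is annihilated by an element $u\in Q$ that is a non-zero divisor on $R$.}
The module $T_Y(R)$ is finitely generated, since $Y$ is proper. By prime avoidance, it is enough to show that it vanishes at each associated prime $\fp$ of $I$. Its localization at $\fp$ is $T_Z(R)$, where $Z=Y\times_{\Spec Q}\Spec Q_\fp$.

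Since $\hgt\fp\le c$, the module $R_\fp$ has a $Q_\fp$-free resolution $F$ with $F_i=0$ for $i>c$. The map $F_c\to F_{c-1}$ is injective, and it remains so on $Z$, which is integral and birational over $\Spec Q_\fp$. So the homology sheaves of $\cO_Z\lot_QR$ lie in degrees less than $c$. The complex $\cM_Z$ lies in degrees at least $c$, and hence $T_Z(R)=0$.

\emph{Step 2: for $X$ as in Theorem \ref{kodaira}, the functor $T_X$ preserves injections between modules of finite length.}
Let $N$ have finite length. We claim that for all $a,j\ge0$,
\begin{equation}\label{amp}
H^i\Bigl(\RG\bigl(X,(\cK_X^\vee)^{\otimes j}\otimes\cL_X^{-a}\bigr)\lot_QN\Bigr)=0\qquad\text{for } i<-j.
\end{equation}
For any complex $D$ of $Q$-modules we have $D\lot_QN\simeq\RG_\fn(D)\lot_QN$. Since $\pd_QN\le n$, the case $j=0$ follows from Theorem \ref{kodaira}. The general case follows by induction on $j$. For this, tensor the dual of \eqref{taut},
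\[0\to\cL_X^{-1}\to A_1^\vee\otimes_Q\cO_X\to\cK_X^\vee\to0,\]
with $(\cK_X^\vee)^{\otimes(j-1)}\otimes\cL_X^{-a}$ and use the long exact sequence.

The terms of $\cM_X^\vee$ lie in cohomological degrees at least $c$, and are sums of $(\cK_X^\vee)^{\otimes j}$ with $j\le c$. So \eqref{amp} shows that $\RG(X,\cM_X^\vee)\lot_QN$ has no cohomology in negative degrees. Applying this to the cokernel of an injection proves the assertion.

\emph{Step 3: passage to the fiber.}
Choose $i$ so large that
\begin{equation}\label{inj}
\Tor^Q(R,k)\to\Tor^Q(R/\fm^i,k)
\end{equation}
is injective. To see that this is possible, compute both sides with the Koszul complex $K$ of $R$ on a minimal generating set of $\fn$. A class in the kernel is represented by a cycle in $\fm^iK$. For $i\gg0$ the Artin--Rees lemma puts all such cycles in $\fm Z(K)$, which consists of boundaries.

Since $u$ is a non-zero divisor on $R$, the Artin--Rees lemma also gives an integer $j$ such that $\fb=(\fm^j:_Ru)$ is contained in $\fm^i$. Let $\theta_X\in T_X(R)$ be the pullback of $\theta$. By Step 1 we have $u\theta_X=0$, so $\theta_X$ is killed by the composite
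\[R\to R/\fb\xrightarrow{\ u\ }R/\fm^j.\]
The second map is an injection between modules of finite length. By Step 2, the image of $\theta_X$ in $T_X(R/\fb)$ is zero, and therefore so is its image in $T_X(R/\fm^i)$.

Now pull back to a point $x\in X$ over $y$. We find that the composite
\[H_*(\cM(y))\to\Tor^Q(R,k)\to\Tor^Q(R/\fm^i,k)\]
is zero after extending scalars to $k(x)$, hence is zero. The injectivity of \eqref{inj} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We first show that $(\oA_+)^{c+1}=0$, and that $(\oA_+)^c=0$ if $\ell(I)>c$. By Section \ref{conv}, for these two statements we may assume that $Q$ is complete and $k$ is algebraically closed.

The $c$-fold product on $\oA$ is induced by a morphism of complexes $A^{\otimes c}\to A$ lifting the identity of $R$. Pull this morphism back to $Y$ and restrict it to $\cM=\cI^{\otimes c}$. Theorem \ref{key} applies, and gives $\cI(y)^c=0$ in $\oA$ for every closed point $y$. We can write $\oA_+=ka\oplus\cI(y)$ with $a\in\oA_1$. Since $a^2=0$, it follows that $(\oA_+)^{c+1}=0$. If $\ell(I)>c$, then $(\oA_+)^c=0$ by Lemma \ref{hyper}.

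Return to the original ring, and assume that it is reduced and equidimensional, so that $c=\hgt I$. If $R$ is not a complete intersection, then $\ell(I)>c$ by the theorem of Cowsik and Nori. If it is one, then $\oA$ is an exterior algebra on $c$ generators.
\end{proof}

\section{Ideals of height two}

In this section we prove Theorem \ref{thmA}. We first recall what we need from \cite{Bu}.

\begin{defn}
An \emph{\Ai-structure} on $A$ is a sequence of $Q$-linear maps $m_p:A[1]^{\otimes p}\to A[1]$ of degree $-1$, for $p\ge1$, with the following properties.
\begin{enumerate}
\item The map $m_1$ is the differential of $A[1]$.
\item The endomorphism $b=\sum1^{\otimes i}\otimes m_p\otimes1^{\otimes j}$ of $\bigoplus_{q\ge1}A[1]^{\otimes q}$ satisfies $b^2=0$.
\item If one argument is $1\in A_0$, then $m_2$ returns the other argument up to the usual sign, and $m_p$ returns zero for $p\ge3$.
\end{enumerate}
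The structure is \emph{minimal} if $\om_p=m_p\otimes k$ vanishes on $\oA_+[1]^{\otimes p}$ for all $p\ge2$.
\end{defn}

An \Ai-structure on $A$ always exists \cite[Proposition 3.6]{Bu}. If $I\subseteq\fn^2$, then $R$ is Golod if and only if $A$ has a minimal one \cite[Theorem 6.13]{Bu}.

\begin{prop}\label{minimal}
If $c=2$ and $\ell(I)\ge3$, then every \Ai-structure on $A$ is minimal.
\end{prop}

\begin{proof}
By Section \ref{conv} we may assume that $Q$ is complete and $k$ is algebraically closed. Let $p\ge2$, and assume that $\om_q$ vanishes on $\oA_+[1]^{\otimes q}$ for all $q<p$. This holds for $q=1$ because $A$ is a minimal resolution. We prove the same for $\om_p$.

Extend the maps $m_q$ linearly to $\cA$. If one argument of $m_q$ lies in $\cI[1]$, then so does its value. For $q=1$ this says that $\cI$ is a subcomplex. For $q\ge2$ it follows from (3) if some argument lies in $\cA_0[1]$. Otherwise the value has degree at least $2q-1\ge3$, and so lies in $\cA_{\ge2}[1]$.

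Consequently, if we set
\[\cN=\bigoplus_{q=2}^p\cI[1]\otimes\cA[1]^{\otimes(q-2)}\otimes\cI[1],\]
then $\cA[1]\oplus\cN$ is stable under $b$. Give $\cN$ the differential $b'$ of the quotient by $\cA[1]$, and let $\theta=\sum_qm_q:\cN\to\cA[1]$ be the remaining component of $b$. The equation $b^2=0$ gives $m_1\theta+\theta b'=0$. So $\theta$ is a morphism of complexes
\[\cN[-2]\to\cA.\]
The complex $\cN[-2]$ is bounded and lies in degrees at least $2$. Its terms are finite sums of copies of $\cO_Y$, $\cK$ and $\cK^{\otimes2}$. Thus Theorem \ref{key} applies to $\theta$.

Let $y$ be a closed point of $Y$. Consider $\xi=a_1\otimes\dots\otimes a_p$, with all $a_i\in\oA_+[1]$ and with $a_1,a_p\in\cI(y)[1]$. By the induction hypothesis, $\xi$ is a cycle of $\cN(y)$. Its image under $\theta$ is $\om_p(\xi)$, so $\om_p(\xi)=0$.

For fixed $a_2,\dots,a_{p-1}$, the bilinear map $(a_1,a_p)\mapsto\om_p(a_1\otimes\dots\otimes a_p)$ therefore vanishes on $\cI(y)\times\cI(y)$ for every $y$. Since $\ell(I)>2$, it is zero by Lemma \ref{hyper}.
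\end{proof}

For radical ideals, Theorem \ref{thmA} now follows from the theorem of Cowsik and Nori. We reduce to that case with a generic Bourbaki ideal; compare \cite{SUV}.

\begin{lem}\label{deform}
Assume that every associated prime of $I$ has height two. There are a finite set of variables $\mathbf u$ and a radical ideal $\wt I$ of $\wt Q=Q[\mathbf u]_{(\fn,\mathbf u)}$, all of whose associated primes have height two, such that $\mathbf u$ is a regular sequence on $\wt R=\wt Q/\wt I$ and $\wt R/\mathbf u\wt R=R$.
\end{lem}

\begin{proof}
A set of $r$ generators of $\Ext^1_Q(I,Q)$ defines an extension
\[0\to Q^r\xrightarrow{\phi}N\to I\to0\]
in which $N$ has rank $r+1$ and $\Ext^1_Q(N,Q)=0$. Let $\fp$ be a prime of $Q$. If $\hgt\fp\le2$, then $I_\fp$ and $N_\fp$ have projective dimension at most one, so $N_\fp$ is free. If $\hgt\fp\ge3$, then $\fp$ is not associated to $R$, so $I_\fp$ and $N_\fp$ have depth at least two.

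Since $Q$ is factorial, there is a map $\det:\bigwedge^{r+1}N\to(\bigwedge^{r+1}N)^{\vee\vee}\cong Q$. It is an isomorphism wherever $N$ is free. Let $e_1,\dots,e_r$ be the basis of $Q^r$, and define $\psi:N\to Q$ by
\[\psi(z)=\det\bigl(\phi(e_1)\wedge\dots\wedge\phi(e_r)\wedge z\bigr).\]
This factors through a map $I\to Q$. As $I$ has grade two, that map is multiplication by an element of $Q$. The element is a unit, because $\psi$ is onto at every prime of height one. So
\begin{equation}\label{bourbaki}
0\to Q^r\xrightarrow{\phi}N\xrightarrow{\psi}Q
\end{equation}
is exact, and $\psi$ has image $I$.

Let $z_1,\dots,z_s$ generate $N$, and let $\mathbf u=(u_{ij})$ be an $r\times s$ matrix of variables. Set $\wt\phi(e_i)=\phi(e_i)+\sum_ju_{ij}z_j$, and define $\wt\psi$ from $\wt\phi$ by the formula above. This gives a complex
\begin{equation}\label{generic}
0\to\wt Q^r\xrightarrow{\wt\phi}N\otimes_Q\wt Q\xrightarrow{\wt\psi}\wt Q.
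\end{equation}
Let $\wt I$ be the image of $\wt\psi$. The sequence $\mathbf u$ is regular on each term of \eqref{generic}, and the reduction modulo $\mathbf u$ is \eqref{bourbaki}. Apply the long exact homology sequence and Nakayama's lemma one variable at a time. It follows that \eqref{generic} is exact, that $\mathbf u$ is regular on $\wt R$, and that $\wt R/\mathbf u\wt R=R$.

Let $\fq$ be an associated prime of $\wt R$, and set $\fp=\fq\cap Q$. Suppose that $\hgt\fp\ge3$. Then the three terms of \eqref{generic} have depths at least $3,2,3$ at $\fq$. The depth lemma gives $\depth\wt R_\fq\ge1$, a contradiction.

Hence $N_\fp$ is free, and some $r+1$ of the $z_j$ form a basis. In this basis, the entries of the matrix of $\wt\phi$ are part of a system of polynomial variables for $Q_\fp[\mathbf u]$ over $Q_\fp$. So $\wt I_\fq$ is a localization of the ideal of maximal minors of a generic $(r+1)\times r$ matrix over a regular domain. That ideal is prime of height two. Therefore $\wt I_\fq=\fq\wt Q_\fq$ and $\hgt\fq=2$. As this holds for every associated prime, $\wt I$ is radical.
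\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Assume that $R$ is not a complete intersection. Take $\wt R=\wt Q/\wt I$ as in Lemma \ref{deform}, and let $\wt A$ be its minimal $\wt Q$-free resolution. Then $\wt A/\mathbf u\wt A\cong A$, so $\wt I$ needs at least three generators. Since $\wt I$ is radical of height two, the theorem of Cowsik and Nori gives $\ell(\wt I)\ge3$. By Proposition \ref{minimal}, $\wt A$ has a minimal \Ai-structure. Its reduction modulo $\mathbf u$ is a minimal \Ai-structure on $A$, and so $R$ is Golod.
\end{proof}

\begin{ex}
Neither hypothesis on the associated primes can be dropped. The ideal $(x^2,xy,z^2,zw)$ of $k[[x,y,z,w]]$ has height two and has embedded primes. Its quotient is not a complete intersection, and is not Golod, since the classes of $x^2$ and $z^2$ in $\oA_1$ have a non-zero product. The submaximal Pfaffians of a generic alternating $5\times5$ matrix generate a prime ideal of height three. Its quotient is not a complete intersection, and has $\oA_1\oA_2\ne0$.
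\end{ex}

\section{Poincar\'e series in four variables}\label{four}

In this section we prove Theorem \ref{thmC}. Now $k$ is any field, and
\[P=k[y_1,\dots,y_4],\qquad Q=k[x_1,\dots,x_4]\]
are standard graded. For a graded module $S$ over either ring, $H(S)$ is its Koszul homology on the variables. It has a homological and an internal degree. The \emph{weight} of a class is the internal degree minus the homological degree, which is the degree of the coefficients of a cycle representing it. For a graded vector space $V$ we write $V(t)=\sum\dim V_i\,t^i$, using the homological degree.

For a dg $k$-algebra $B$, or a graded algebra with zero differential, $\Po BM$ is the series of $H_*(M\lot_Bk)$. We use two standard formulas. If $R=Q/I$, where $I$ is generated in degrees at least two, and $K$ is the Koszul complex of $R$, then
\begin{equation}\label{koszul}
\Po Rk=(1+t)^4\,\Po Kk
\end{equation}
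by \cite[3.2]{Av78}. If $B$ is a connected graded commutative algebra and $M$ is a positively graded $B$-module, both of finite dimension, then the trivial extension satisfies
\begin{equation}\label{trivext}
\Po{B\ltimes M}k=\frac{\Po Bk}{1-t\Po BM};
\end{equation}
see \cite{Gu} and \cite[Appendix A]{Av12}.

Fix $r\ge1$, and set $d=2r+5$ and $\delta=d+r+1$, so that $2\delta+2<3d$. In $P$, put
\begin{align*}
J_1&=y_1(y_1,y_2)^r,&g_1&=y_1^d,\\
J_2&=y_3(y_3,y_4)^r,&g_2&=y_4^d,\\
J_3&=(y_1+y_3)(y_1+y_3,\,y_2+y_4)^r,&g_3&=(y_2+y_3)^d.
\end{align*}
Let $S=P/(g_1J_1+g_2J_2+g_3J_3)$ and $U_i=H_{\ge1}(P/g_iJ_i)$. Up to a shift, $g_iJ_i$ is isomorphic to the $r$th power of an ideal generated by two independent linear forms. So $U_i$ has dimension $r+1$ in bidegree $(1,\delta)$, has dimension $r$ in bidegree $(2,\delta+1)$, and is zero elsewhere. For degree reasons, $U_i^2=0$.

\begin{lem}\label{wedge}
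Multiplication identifies
\[k\oplus\bigoplus_iU_i\oplus\bigoplus_{i<j}U_i\otimes U_j\]
with the part of $H(S)$ of internal degree less than $3d$.
\end{lem}

\begin{proof}
Let $D$ be the derived tensor product over $P$ of the three rings $P/g_iJ_i$. The map $D\to H_0(D)=S$ induces the multiplication map $\bigotimes_iH(P/g_iJ_i)\to H(S)$. So it is enough to show that $H_{\ge1}(D)$ vanishes in internal degrees less than $3d$. There are exact sequences
\[0\to(P/J_i)(-d)\to P/g_iJ_i\to P/(g_i)\to0.\]
They reduce us to the same statement for each derived tensor product $D_T$, where $T\subseteq\{1,2,3\}$, whose $i$th factor is $(P/J_i)(-d)$ for $i\in T$ and is $P/(g_i)$ otherwise.

Let $\{i,j,l\}=\{1,2,3\}$. The complex $D_\emptyset$ has no higher homology, since $g_1,g_2,g_3$ is a regular sequence. The two linear forms used in $J_i$, together with those underlying $g_j$ and $g_l$, are linearly independent. So $g_j,g_l$ is a regular sequence on $P/J_i$, and $D_{\{i\}}$ has no higher homology. The four linear forms used in $J_i$ and $J_j$ are also independent. So $D_{\{i,j\}}$ is the Koszul complex of $g_l$ on $(P/(J_i+J_j))(-2d)$, whose first homology lies in degrees at least $3d$. Finally, all the homology of $D_{\{1,2,3\}}$ lies in degrees at least $3d$.
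\end{proof}

We next impose arbitrary linear relations on some of the products of homological degree four.

\begin{prop}\label{realize}
Let $W$ be a subspace of $(U_1\otimes U_3)\oplus(U_3\otimes U_2)$ concentrated in homological degree four. Set
\[B=(k\ltimes U_1)\otimes(k\ltimes U_2),\qquad M'=\frac{(U_1\otimes U_3)\oplus(U_3\otimes U_2)}W,\qquad M=U_3\oplus M'.\]
Here $U_1,U_2$ act on $U_3\subset M$ in the evident way, and act trivially on $M'$. For each $h\in\{2,3,4\}$ there is a homogeneous ideal $I\subset Q$, of finite colength in an ideal generated by $h$ variables, such that $R=Q/I$ satisfies
\[\Po Rk=(1+t)^4\,\Po{B\ltimes(M\oplus L)}k\]
for some finite-dimensional graded $B$-module $L$ with $B_+L=0$.
\end{prop}

\begin{proof}
Let $S'=S\otimes_PQ$, where $y_i$ maps to $x_i^2$. By flatness, $H(S')\cong H(S)$ as algebras, with internal degrees doubled. In $H(S')$ the spaces $U_i$ lie in weights $2\delta-1$ and $2\delta$. Their products have weight at most $4\delta$, and $W$ has weight $4\delta$.

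Let $e_1,\dots,e_4$ be the generators of the Koszul complex, and let $\Lambda$ be the exterior algebra on them over $k$. Since $H_4(S')=\soc(S')\,e_1e_2e_3e_4$, we may regard $W$ as a subspace of $\soc(S')_{4\delta}$.

We claim that $\soc(S')\otimes\Lambda^{\le3}$ consists of boundaries. The ring $S'$ is free over $S$ on the squarefree monomials, so each socle element has the form $\sigma=x_1x_2x_3x_4s$ with $s\in\soc(S)$. Let $e_T$ be a monomial of $\Lambda$ not involving $e_i$, and set $\sigma_i=s\prod_{j\ne i}x_j$. Then $x_j\sigma_i=0$ for $j\ne i$. Hence $\partial(\sigma_ie_ie_T)=\sigma e_T$, which proves the claim.

Let $\fa$ be the ideal of height $h$ among $(x_1,x_3)$, $(x_1,x_2,x_3)$ and $(x_1,\dots,x_4)$. It contains the defining ideal of $S'$, since each $J_i$ lies in $(y_1,y_3)$. Also $W\subseteq\fa S'$, because $Q/\fa$ has no socle in positive degree. Define
\[\fb=W\oplus(\fa S')_{>4\delta},\qquad R=S'/\fb=Q/I.\]
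Then $\fa/I$ vanishes in degrees greater than $4\delta$, while $H(Q/\fa)$ has weight zero. Moreover, $I$ is generated in degrees at least $2\delta$. Therefore
\begin{equation}\label{window}
H_{\ge1}(R)\text{ lies in weights }2\delta-1,\dots,4\delta.
\end{equation}

The homology $H(\fb)$ is zero in weights less than $4\delta$, and is $W\otimes\Lambda$ in weight $4\delta$. Consider the long exact sequence of $0\to\fb\to S'\to R\to0$, whose connecting map raises weight by one. It shows that $H(S')\to H(R)$ is onto in weights at most $4\delta-2$. Together with the claim, it also shows that in weights at most $4\delta$ the kernel is exactly $W\subseteq H_4(S')$. By Lemma \ref{wedge}, $H(R)$ therefore contains $B\oplus M$.

A class in $H_{\ge1}(S')$ of weight at most $2\delta+1$ comes from a class in $H(S)$ of internal degree at most $\delta+2$. By Lemma \ref{wedge}, it lies in $\bigoplus U_i$. So a bigraded complement $L$ of $B\oplus M$ in $H(R)$ lies in weights at least $2\delta+2$. By \eqref{window}, $L$ annihilates $H_{\ge1}(R)$, and all triple products in $H_{\ge1}(R)$ vanish. Thus
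\[H(R)\cong B\ltimes(M\oplus L).\]

By Kadeishvili's theorem \cite{Kad}, the augmentation ideal of the Koszul complex $K$ of $R$ is \Ai-quasi-isomorphic to $H_{\ge1}(R)$, equipped with its product and with higher operations that preserve internal degree. The operation with $p$ arguments raises homological degree by $p-2$. For $p\ge3$ its values have weight at least $p(2\delta-1)-(p-2)>4\delta$, and so are zero. The bar constructions of $K$ and of the algebra $H(R)$ are therefore quasi-isomorphic. The result now follows from \eqref{koszul}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Write $\Gamma=T/\fr$, where $T$ is the tensor algebra on $\Gamma_1$. Choose $e\ge1$ such that $\fr$ is generated in degrees at most $e+1$, and choose $r\ge\max\{1,\dim\Gamma_1,\dim\Gamma_e\}$. We apply Proposition \ref{realize}, with $W$ to be chosen below.

For $i=1,2$, let $T_i$ be the tensor algebra on $E_i=(U_i[1])^*$, and let $C=U_3^*$. We give a dual space the same degrees as the original. So $E_i$ lies in degrees $2,3$, and $C$ lies in degrees $1,2$. With $\vartheta=1-(r+1)t^2-rt^3$, we have $T_i(t)=\vartheta^{-1}$ and $\Po Bk=\vartheta^{-2}$. Thus \eqref{trivext} gives
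\begin{equation}\label{first}
\frac{(1+t)^4}{\Po Rk}=\vartheta^2-tL(t)-t\vartheta^2\Po BM.
\end{equation}

We compute $M\lot_Bk=k\lot_{k\ltimes U_1}M\lot_{k\ltimes U_2}k$ with bar constructions. Since $U_i^2=0$, the differential only multiplies an element of $U_3$ by its left or right neighbor. The dual complex therefore consists of one map, which raises degree by one:
\begin{equation}\label{twoterm}
T_1\otimes W^\perp\otimes T_2\longrightarrow T_1\otimes C\otimes T_2,\qquad\tau\otimes\rho\otimes\tau'\longmapsto\pm\,\tau\rho\tau'.
\end{equation}
Here $W^\perp\subseteq(E_1\otimes C)\oplus(C\otimes E_2)$ is the annihilator of $W$, graded in the source of \eqref{twoterm} as the dual of $M'$. Those signs of the bar differential that depend on the two factors being multiplied are built into the pairing that defines $W^\perp$.

The cokernel $N$ of \eqref{twoterm} is the $T_1$-$T_2$-bimodule with generators $C$ and relations $W^\perp$. Counting dimensions to find the kernel, we obtain
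\begin{equation}\label{second}
\Po BM=(1+t^{-1})N(t)+\bigl(M'(t)-t^{-1}C(t)\bigr)\vartheta^{-2}.
\end{equation}

Choose surjections $E_1\to\Gamma_1$, $E_2\to\Gamma_1$ and $C\to\Gamma_e$, each vanishing in the lower of the two degrees of its source. Define $W$ by
\[W^\perp=\ker\bigl((E_1\otimes C)\oplus(C\otimes E_2)\to\Gamma_{e+1}\bigr),\]
where the map is given by multiplication in $\Gamma$. This kernel contains everything below the top degree. So $W$ is concentrated in homological degree four, as required.

Let $C'$ be the kernel of $C\to\Gamma_e$. It is annihilated in $N$ by $E_1$ and $E_2$. We claim that the natural surjection $N/C'\to\Gamma_{\ge e}$ is bijective. Both $E_1\otimes C$ and $C\otimes E_2$ map onto $\Gamma_{e+1}$, so $E_1C=CE_2$ in $N$, and hence $N=T_1C=CT_2$. The kernels of the maps $E_i\to\Gamma_1$ annihilate $C$, and therefore annihilate $N$. Thus $N/C'$ is a $T$-bimodule generated by $\Gamma_e$.

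Write $[w]$ for the generator given by a word $w\in T$ of length $e$. The relations include $x[wy]=[xw]y$ for $x,y\in\Gamma_1$ and $w$ of length $e-1$. So bracketing any $e$ consecutive letters of a word gives the same element of $N/C'$. This defines a surjective bimodule map $T_{\ge e}\to N/C'$. It kills $\fr_e$ and $\fr_{e+1}$, which generate the bimodule $\fr_{\ge e}$. It therefore induces a map $\Gamma_{\ge e}\to N/C'$ inverse to the natural one, and the claim follows.

By the claim,
\[N(t)=C(t)+\sum_{j>e}\dim\Gamma_j\;t^{2+3(j-e)}.\]
Substituting this into \eqref{second}, and then into \eqref{first}, gives the formula of the theorem with
\[q(t)=-t^{2-3e}(1+t)\vartheta^2.\]
The last assertion of the theorem follows from the next example.
\end{proof}

\begin{ex}
The following is a version, generated in degree one, of an example of Shearer \cite{She}. Over any field, let
\[\Gamma=k\langle a,b,u,v\rangle/(auv-uva,\ buv-aba,\ b^2a).\]
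Order words by degree and then lexicographically, with $b>a>u>v$. Multiplying $ba^jba^{j+1}$ on the right by $uv$ and reducing gives $ba^{j+1}ba^{j+2}$. So the first two relations, together with the words $ba^jba^{j+1}$ for $j\ge0$, form a Gr\"obner basis. The reduced words are, uniquely, the alternating products of non-empty words of the two forms
\[v^iu^j\qquad\text{and}\qquad(uv)^ma^{i_0}ba^{i_1}\cdots ba^{i_s},\quad i_1\ge\dots\ge i_s\ge0.\]
Therefore
\[\Hilb_\Gamma(t)^{-1}=(1-t)^2+(1-t)(1-t^2)\prod_{j\ge1}(1-t^j)-1.\]
Euler's product has the unit circle as a natural boundary, so this series is transcendental.
\end{ex}

For unmixed ideals, the Poincar\'e series is thus always rational in height at most two, and can be transcendental in height four. One height remains, and our methods do not settle it.

\begin{quest}
If every associated prime of $I$ has height three, must $\Po Rk$ be rational? By \cite{AKM}, the answer is yes when $R$ is Cohen--Macaulay.
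\end{quest}

\begin{thebibliography}{99}

\bibitem{An} D. Anick, \emph{A counterexample to a conjecture of Serre}, Ann. of Math. \textbf{115} (1982), 1--33.

\bibitem{AG} D. Anick and T. H. Gulliksen, \emph{Rational dependence among Hilbert and Poincar\'e series}, J. Pure Appl. Algebra \textbf{38} (1985), 135--157.

\bibitem{Av78} L. L. Avramov, \emph{Small homomorphisms of local rings}, J. Algebra \textbf{50} (1978), 400--453.

\bibitem{Av98} L. L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem{Av12} L. L. Avramov, \emph{A cohomological study of local rings of embedding codepth 3}, J. Pure Appl. Algebra \textbf{216} (2012), 2489--2506.

\bibitem{AKM} L. L. Avramov, A. R. Kustin and M. Miller, \emph{Poincar\'e series of modules over local rings of small embedding codepth or small linking number}, J. Algebra \textbf{118} (1988), 162--204.

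\bibitem{Bh} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BMP} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023), 69--227.

\bibitem{Br} W. Bruns, \emph{On the Koszul algebra of a local ring}, Illinois J. Math. \textbf{37} (1993), 278--283.

\bibitem{Bu} J. Burke, \emph{Higher homotopies and Golod rings}, arXiv:1508.03782.

\bibitem{CN} R. C. Cowsik and M. V. Nori, \emph{On the fibres of blowing up}, J. Indian Math. Soc. \textbf{40} (1976), 217--222.

\bibitem{ELS} L. Ein, R. Lazarsfeld and K. E. Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144} (2001), 241--252.

\bibitem{Gu} T. H. Gulliksen, \emph{Massey operations and the Poincar\'e series of certain local rings}, J. Algebra \textbf{22} (1972), 223--232.

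\bibitem{HH} J. Herzog and C. Huneke, \emph{Ordinary and symbolic powers are Golod}, Adv. Math. \textbf{246} (2013), 89--99.

\bibitem{Jo} D. A. Jorgensen, \emph{A generalization of the Auslander--Buchsbaum formula}, J. Pure Appl. Algebra \textbf{144} (1999), 145--155.

\bibitem{Kad} T. V. Kadeishvili, \emph{On the homology theory of fibre spaces}, Russian Math. Surveys \textbf{35} (1980), no.~3, 231--238.

\bibitem{Kat} L. Katth\"an, \emph{A non-Golod ring with a trivial product on its Koszul homology}, J. Algebra \textbf{479} (2017), 244--262.

\bibitem{LL} R. Lazarsfeld and K. Lee, \emph{Local syzygies of multiplier ideals}, Invent. Math. \textbf{167} (2007), 409--418.

\bibitem{LV} D. Limbu and A. Vraciu, \emph{Golod thresholds of ideals and products of ideals in dimension 3}, arXiv:2611.14876.

\bibitem{MMRS} L. Ma, P. M. McDonald, R. R.G. and K. Schwede, \emph{The Brian\c con--Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, preprint, 2025.

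\bibitem{Mu} T. Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, Algebr. Geom. \textbf{12} (2025).

\bibitem{PS} I. Peeva and B. Sturmfels, \emph{Syzygies of codimension 2 lattice ideals}, Math. Z. \textbf{229} (1998), 163--194.

\bibitem{Rob} P. Roberts, \emph{Cohen--Macaulay complexes and an analytic proof of the new intersection conjecture}, J. Algebra \textbf{66} (1980), 220--225.

\bibitem{Roos05} J.-E. Roos, \emph{Good and bad Koszul algebras and their Hochschild homology connection}, J. Pure Appl. Algebra \textbf{201} (2005), 295--327.

\bibitem{Roos16} J.-E. Roos, \emph{Homological properties of the homology algebra of the Koszul complex of a local ring: examples and questions}, J. Algebra \textbf{465} (2016), 399--436.

\bibitem{Sc} G. Scheja, \emph{\"Uber die Bettizahlen lokaler Ringe}, Math. Ann. \textbf{155} (1964), 155--172.

\bibitem{Sha} J. Shamash, \emph{The Poincar\'e series of a local ring}, J. Algebra \textbf{12} (1969), 453--470.

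\bibitem{She} J. B. Shearer, \emph{A graded algebra with a non-rational Hilbert series}, J. Algebra \textbf{62} (1980), 228--231.

\bibitem{SUV} A. Simis, B. Ulrich and W. V. Vasconcelos, \emph{Rees algebras of modules}, Proc. London Math. Soc. \textbf{87} (2003), 610--646.

\end{thebibliography}
\end{document}
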